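\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Cov}{Cov}
\allowdisplaybreaks

\title{The constant term of the heat trace in Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liouville Brownian motion is Brownian motion time-changed by Gaussian multiplicative chaos. For every $\gamma\in(0,2)$, we prove that its expected heat trace on a closed $\gamma$-Liouville quantum gravity surface of unit area and Euler characteristic $\chi$ is
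\[
\frac{1}{\pi(2-\gamma^2/2)\,t}+\frac{8\chi}{3(16-\gamma^4)}+O(t^{\eps}).
\]
This is the quantum analogue of the McKean--Singer formula. For the Brownian sphere the constant term is $3/5$. We also prove an averaged Polyakov formula for the determinant of the generator. As applications, we verify to first order in the central charge the prediction that weighting by this determinant changes $\gamma$.
\end{abstract}

\section{Introduction}

Liouville quantum gravity (LQG) is a model of random surfaces whose area measure is formally $e^{\gamma h(x)}dx$, where $h$ is a Gaussian free field (GFF) and $\gamma\in(0,2)$. This expression is defined as a Gaussian multiplicative chaos (GMC), see \cite{K,S}. Time-changing Brownian motion by the positive continuous additive functional (PCAF) of this measure gives Liouville Brownian motion \cite{GRV,B}. On a compact surface its generator has eigenvalues $-\lambda_n$, and $\HH(t)=\sum_n e^{-t\lambda_n}$ is called the heat trace.

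For Brownian motion on a closed Riemannian surface with Euler characteristic $\chi$, McKean and Singer \cite{MS} proved
\begin{equation}\label{eq:MS}
\HH(t)=\frac{\text{area}}{2\pi t}+\frac{\chi}{6}+O(t).
\end{equation}
The constant term determines the topology. It also governs the scaling of the determinant of the Laplacian, whose dependence on the conformal factor is given by Polyakov's formula \cite{P}.

Less is known in LQG. Rhodes and Vargas \cite{RV} proved that the spectral dimension is two, as predicted in \cite{ABNRW}. Berestycki and Wong \cite{BW} found the first term of \eqref{eq:MS} in a planar domain, with $1/2\pi$ replaced by $c_\gamma=1/(\pi(2-\gamma^2/2))$, and asked about the next term. Berestycki and Klein \cite{BK} proved that the second term of the expected heat trace of a planar domain is $-t^{-1+\Delta+o(1)}$, where $\Delta$ is the KPZ exponent of the boundary. This boundary term hides any constant term. To our knowledge, no term beyond the first has been identified on a closed surface. See \cite{B2} for a survey.

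A further motivation comes from the determinant. According to \cite{KPZ,Da,DK}, weighting LQG by the $(-c/2)$-th power of the determinant of its Laplacian should replace $Q^2$ by $Q^2-c/6$, where $Q=2/\gamma+\gamma/2$. Ang, Park, Pfeffer and Sheffield \cite{APPS} proved a version of this for regularized approximations of the surface. For the generator of Liouville Brownian motion itself, the statement is recorded in \cite{BK} as a prediction, subject to the determinant being definable. We therefore consider the following question.

\textit{Does the heat trace of a closed LQG surface have a constant term, and is it the one required by this prediction?}

We show that, in expectation, the answer is yes for every $\gamma\in(0,2)$ and every genus. The constant term is $\chi/6$ multiplied by $16/(16-\gamma^4)$. We also compute the variation of the expected logarithm of the determinant under a smooth change of the field. The two results verify the prediction to first order in $c$, for the law of the area and for the law of the field respectively. We do not prove the prediction for $c\neq0$, and we make no claim about almost sure expansions.

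Our starting point is the method of Ooi \cite{O}, who treats the PCAF as the GMC of the occupation measure of the path and applies the tools of GMC theory to it. We use it for Brownian loops. The Mellin transform of the heat trace then becomes an integral of complex moments of such chaoses, and the constant term is a residue created by small loops. Bridge and loop representations of the heat kernel were used in \cite{RV,BW,APPS}, and its Mellin transform in \cite{DB}. Our expansions in small discs are operator product expansions in the spirit of \cite{KRV}. The new ingredients are a treatment of the resonance between small loops and the area constraint, and an exact formula for the mean square radius of a loop under its Liouville clock.

Section \ref{sec:main} gives the setting and the results. Section \ref{sec:proof} contains the proofs, except that of the exact formula just mentioned, which is in Section \ref{sec:ward}. Section \ref{sec:ex} treats examples and the comparison with the prediction. Appendix \ref{app} collects facts on PCAFs of loops.

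\section{Setting and main results}\label{sec:main}

We fix $\gamma\in(0,2)$ and put
\[
Q=\frac2\gamma+\frac\gamma2,\qquad c_\gamma=\frac1{\pi\gamma(Q-\gamma)},\qquad \zeta(z)=\gamma Qz-\frac{\gamma^2z^2}2 .
\]
The zeros of $\zeta$ are $0$ and $1+4/\gamma^2$. The zeros of $\zeta-2$ are $1$ and $4/\gamma^2$, and $\zeta>2$ between them.

Let $\Sigma$ be a closed connected Riemann surface with Euler characteristic $\chi$. Let $g$ be a conformal metric of constant curvature $K$, with area measure $v$, so that $Kv(\Sigma)=2\pi\chi$. Let $h$ be the GFF on $\Sigma$ with zero average and covariance $-\log d(x,y)+O(1)$. The Liouville measure is
\[
\mu=\lim_{r\to0}r^{\gamma^2/2}e^{\gamma h_r}\,dv,
\]
where $h_r$ is the circle average. For a multiple $\nu$ of $\mu$, let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of the form $\frac12\int|\nabla u|^2dv$ on $L^2(\nu)$, and put $\HH_\nu(t)=\sum_{n\ge0}e^{-t\lambda_n}$.

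\begin{definition}\label{def}
If $\chi\le0$, let $W=\mu(\Sigma)^{\chi Q/\gamma}$. If $\chi=2$, choose nonzero smooth functions $f_1,f_2,f_3:\Sigma\to[0,1]$ with disjoint supports, and let
\[
W=\mu(f_1)\mu(f_2)\mu(f_3)\,\mu(\Sigma)^{2Q/\gamma-3}.
\]
The \emph{unit area LQG surface} is $\Sigma$ with the measure $\hat\mu=\mu/\mu(\Sigma)$, under the law weighted by $W/\E[W]$. We write $\mathbf E$ for this expectation, and $\HH=\HH_{\hat\mu}$.
\end{definition}

\begin{remark}
For $\chi\le0$ this is Liouville theory \cite{DRV,GuRV} conditioned on its area. For $\chi=2$, Girsanov's theorem turns the three factors $\mu(f_j)$ into three $\gamma$-insertions at random points. We thus obtain the unit area quantum sphere of \cite{DKRV,AHS}, whose law up to M\"obius maps does not depend on these points. In all cases $W$ is homogeneous in $\mu$ of degree $\chi Q/\gamma$.
\end{remark}

\begin{theorem}\label{thm:heat}
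For every $\gamma\in(0,2)$ and every $\Sigma$, there exists $\eps>0$ such that, as $t\to0$,
\[
\mathbf E[\HH(t)]=\frac{c_\gamma}{t}+a_{\gamma,\chi}+O(t^{\eps}),\qquad a_{\gamma,\chi}=\frac{\chi}{6}\cdot\frac{16}{16-\gamma^4}.
\]
\end{theorem}

For the second result, let $D\subset\mathbb R^2$ be a bounded domain, $h$ the Dirichlet GFF on $D$ and $\mu$ its Liouville measure. Now $\HH_\nu$ denotes the Dirichlet heat trace. Fix a smooth function $\theta:(0,\infty)\to[0,1]$ that equals $0$ near $0$ and $1$ near $\infty$, and put
\[
\mathcal L_\delta(\nu)=\int_0^\infty\theta(t/\delta)\Big(\HH_\nu(t)-\frac{c_\gamma\nu(D)}{t}\Big)\frac{dt}t .
\]
This is minus the logarithm of the determinant, with a cutoff at time $\delta$ and with the area term removed.

\begin{theorem}\label{thm:polyakov}
For every $\gamma\in(0,2)$ and $\psi\in C_c^\infty(D)$,
\[
\lim_{\delta\to0}\E\big[\mathcal L_\delta(e^{\gamma\psi}\mu)-\mathcal L_\delta(\mu)\big]=\frac1{12\pi Q^2}\int_D|\nabla\psi|^2dx .
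\]
\end{theorem}

\begin{remark}
The right side is the classical Polyakov action of $\psi/Q$. The naive conformal factor would be $\gamma\psi/2$.
\end{remark}

\section{Proof of the main results}\label{sec:proof}

By Lemma \ref{lem:trace}, the Mellin transform of $\HH$ is an integral over loops of complex powers of their Liouville length. We expand these powers for a small loop in Subsection \ref{sec:small}. The weight $W$ correlates the loop with the rest of the surface, and we control this correlation in Subsection \ref{sec:disc}. We then continue the Mellin transform meromorphically in Subsection \ref{sec:cont} and deduce the theorems in Subsection \ref{sec:end}.

Throughout, $\eps>0$ is sufficiently small and
\[
\mathcal S=\{z:-\eps\le\re z\le1+\eps\},\qquad a=\re z .
\]
Constants $C$ may change from line to line, and $C_z$ stands for $C(1+|z|)^C$. A bound on a function having a simple pole at $0$ or $1$ refers to that function multiplied by $z(z-1)$.

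\subsection{Expansion for small loops}\label{sec:small}

Let $\D_r$ be the open disc of radius $r$ about $0$, and $\D=\D_1$. For a planar field $\phi$, let $\mu_\phi$ be its Liouville measure and $A_\phi(\ell)$ the total PCAF of a loop $\ell$. We write $\av{f}$ and $\av{f}_\circ$ for the averages of $f(\ell_t)$ with respect to the Liouville clock and the ordinary clock respectively.

Let $b$ be the planar Brownian bridge of duration $1$ from $0$ to $0$, and $|b|_\infty=\sup_t|b_t|$. Let $\n$ be the finite measure obtained as the image of $\pi^{-1}|b|_\infty^2\PP(db)$ under $b\mapsto\omega=b/|b|_\infty$. Here and below, a dilation of a loop includes the Brownian scaling of time. The change of variables $r=\sqrt T|b|_\infty$ shows that the planar loop measure is
\[
dx\,\frac{dT}{2\pi T^2}\,\PP(db)=dx\,\frac{dr}{r^3}\,\n(d\omega),\qquad \ell=x+\sqrt Tb=x+r\omega .
\]

Let $L$ be the whole plane GFF with zero average on the unit circle. On $\overline\D$ its covariance is $-\log|y-y'|$. On $\D$ we have $L=h^{\D}+\psi^*$, where $h^\D$ is a Dirichlet GFF and $\psi^*$ is an independent harmonic field. We have $\psi^*(0)=0$, and $\nabla\psi^*(0)$ is a standard Gaussian vector. For $s\le1$, the field $L(s\,\cdot)$ has the law of $L$ plus an independent Gaussian constant of variance $\log(1/s)$. Therefore
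\begin{equation}\label{eq:scale}
\E[A_L(s\omega)^z]=s^{\zeta(z)}\E[A_L(\omega)^z],
\end{equation}
and the same holds if averages of functions of $\omega$ are inserted on both sides.

With $A=A_L(\omega)$, we define
\begin{align*}
B_0(z)&=\n\E[A^z],& B_1(z)&=\tfrac{\gamma^2z}4\,\n\E\big[A^z\big(\av{|\omega|^2}+(z-1)|\av\omega|^2\big)\big],\\
B_2(z)&=\tfrac{\gamma z}4\,\n\E[A^z\av{|\omega|^2}],& B_3(z)&=\n\E[A^z\av{|\omega|^2}_\circ].
\end{align*}
By Lemma \ref{lem:mom}, these functions are holomorphic near $\mathcal S$ and bounded by $C_z$. Directly from the definition of $\n$,
\[
B_0(1)=\frac1\pi,\qquad B_3(0)=\frac1\pi\int_0^1\E|b_t|^2dt=\frac1{3\pi}.
\]
The proof of the next identity is postponed to Section \ref{sec:ward}.

\begin{proposition}\label{prop:ward}
Let the Liouville clock of $b$ be defined by an independent whole plane GFF. Then
\[
\E\big[\av{|b|^2}-|\av b|^2\big]=\frac1{3\gamma Q}.
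\]
Consequently $B_1'(0)=\gamma/(12\pi Q)$.
\end{proposition}

Let $\|\psi\|$ denote the $C^3$ norm on $\overline\D_{1/2}$, and put $\Theta_z(s,\psi)=\n\E[A_{h^\D+\psi}(s\omega)^z]$.

\begin{lemma}\label{lem:exp}
Let $\psi$ be smooth with $\psi(0)=0$. For $s\le1/2$ and $z\in\mathcal S$,
\begin{multline}\label{eq:exp}
\Theta_z(s,\psi)=s^{\zeta(z)}\Big\{B_0(z)+s^2B_1(z)\big(|\nabla\psi(0)|^2-2\big)+s^2B_2(z)\Delta\psi(0)\Big\}\\
+O\big(C_ze^{C\|\psi\|}s^{\zeta(a)+3}\big),
\end{multline}
and
\begin{equation}\label{eq:exp2}
\n\E\big[A_{h^\D+\psi}(s\omega)^z\av{|\omega|^2}_\circ\big]=s^{\zeta(z)}B_3(z)+O\big(C_ze^{C\|\psi\|}s^{\zeta(a)+1}\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $A=A_{h^\D}(s\omega)$. Adding $\psi$ to the field multiplies the clock by $e^{\gamma\psi}=e^{O(s\|\psi\|)}$. Taking $\psi=\psi^*$ and using independence and \eqref{eq:scale}, we get $\n\E[A^a]\le Cs^{\zeta(a)}$. Now consider an expression of the form
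\[
\n\E[A^z\times\text{a product of averages of bounded functions}].
\]
In it we may replace $h^\D$ by $h^\D+\psi$, or by $L$, with an error $O(C_ze^{C\|\psi\|}s^{\zeta(a)+1})$. This proves \eqref{eq:exp2}.

Next, $\Theta_z(s,\psi)=\n\E[A^z\av{e^{\gamma\psi}}^z]$, and
\[
\av{e^{\gamma\psi}}^z=1+z\gamma\av\psi+\frac{z\gamma^2}2\av{\psi^2}+\frac{z(z-1)\gamma^2}2\av\psi^2+O(C_ze^{C\|\psi\|}s^3).
\]
Both $h^\D$ and $\n$ are invariant under rotations, so we may average over rotations of $\psi$. Up to $O(e^{C\|\psi\|}s^3)$, the quantities $\av\psi$, $\av{\psi^2}$ and $\av\psi^2$ then become
\[
\tfrac{s^2}4\Delta\psi(0)\av{|\omega|^2},\qquad \tfrac{s^2}2|\nabla\psi(0)|^2\av{|\omega|^2},\qquad \tfrac{s^2}2|\nabla\psi(0)|^2|\av\omega|^2 .
\]
We replace $h^\D$ by $L$ in these terms and use \eqref{eq:scale}. Up to the error in \eqref{eq:exp}, this gives
\[
\Theta_z(s,\psi)=\Theta_z(s,0)+s^{\zeta(z)+2}\big\{B_1(z)|\nabla\psi(0)|^2+B_2(z)\Delta\psi(0)\big\}.
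\]
Take $\psi=\psi^*$ and average. The left side becomes $s^{\zeta(z)}B_0(z)$, and the braces become $2B_1(z)$. This identifies $\Theta_z(s,0)$ and proves \eqref{eq:exp}.
\end{proof}

For $a>1$, define $P_z(\psi)=\int_0^{1/2}\Theta_z(s,\psi)s^{-3}ds$. Integrating \eqref{eq:exp}, we obtain
\[
P_z(\psi)=\frac{2^{2-\zeta(z)}B_0(z)}{\zeta(z)-2}+\frac{2^{-\zeta(z)}}{\zeta(z)}\Big\{B_1(z)\big(|\nabla\psi(0)|^2-2\big)+B_2(z)\Delta\psi(0)\Big\}+\text{remainder}.
\]
The remainder is holomorphic on $\mathcal S$. It vanishes at $z=0$, because the error in \eqref{eq:exp} does. Since $B_1(0)=B_2(0)=0$, there is no pole at $0$. Using $\zeta'(0)=\gamma Q$, $\zeta'(1)=\gamma(Q-\gamma)$ and Proposition \ref{prop:ward}, we get the following.

\begin{corollary}\label{cor:P}
The function $P_z(\psi)$ extends meromorphically to $\mathcal S$ and is bounded by $C_ze^{C\|\psi\|}$. Its only pole is simple, at $z=1$, with residue $c_\gamma$. For a constant $\kappa$ depending only on $\gamma$,
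\[
P_0(\psi)=-2\n(1)+\frac{|\nabla\psi(0)|^2-2}{12\pi Q^2}+\kappa\,\Delta\psi(0).
\]
\end{corollary}

\subsection{Reduction to a disc}\label{sec:disc}

Multiplying $g$ by a constant does not change Definition \ref{def}. We may therefore assume that every $x\in\Sigma$ is the centre of a conformal chart $\D_4$ in which
\[
g=e^{2\varphi}|dy|^2,\qquad e^{\varphi}=(1+K|y|^2/4)^{-1}.
\]
We may also assume that each chart meets at most one of the supports of the $f_j$.

We call a rooted loop \emph{small} if it stays in $\overline\D_{1/2}$ in the chart centred at its root, and \emph{large} otherwise. Let $\Lambda$ be the loop measure of $\Sigma$, and let $\hat A=A/\mu(\Sigma)$ be the length of a loop for $\hat\mu$. By \eqref{eq:root},
\begin{equation}\label{eq:M}
\mathcal M(z):=\int_{\rm small}\E[W\hat A^z]\,d\Lambda=\int_\Sigma v(dx)\,\E\Big[W\mu(\Sigma)^{-z}\int_0^{1/2}Y_r\frac{dr}{r^3}\Big],
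\end{equation}
where, in the chart at $x$,
\begin{equation}\label{eq:Y}
Y_r=\n\big[A(r\omega)^z/\av{e^{2\varphi}}_\circ\big],\qquad \frac1{\av{e^{2\varphi}}_\circ}=1+\frac K2r^2\av{|\omega|^2}_\circ+O(r^4).
\end{equation}

Fix $x$. We apply Girsanov's theorem twice to the last expectation in \eqref{eq:M}.

First, choose from a fixed finite family a smooth probability density $\varrho$ that vanishes on the chart. Adding a constant $c$ to $h$ multiplies the integrand by $e^{\chi Qc}$. So we may replace $h$ by $h-(h,\varrho)$ if we insert the factor $e^{\chi Q(h,\varrho)}$. This factor shifts the field by a smooth function $u$ with $-\Delta_gu=2\pi\chi Q(\varrho-1/v(\Sigma))$. In the chart the right side equals $-QK$, so $u+Q\varphi$ is harmonic there.

Second, when $\chi=2$, two of the factors $\mu(f_j)$ have supports disjoint from the chart. We turn them into two $\gamma$-insertions. This adds a harmonic function to the field in the chart.

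The expectation thus becomes an integral, against a positive measure of bounded mass, of expressions
\begin{equation}\label{eq:local}
\E\Big[F_z(\mu)\int_0^{1/2}Y_r\frac{dr}{r^3}\Big],\qquad F_z(\nu)=\nu(f)\,\nu(\Sigma)^{\beta-1-z}.
\end{equation}
For $\chi\le0$ we have $f=1$ and $\beta=\chi Q/\gamma$. For $\chi=2$, $f$ is the remaining $f_j$ and $\beta=4/\gamma^2-1$. In \eqref{eq:local} the field is Gaussian. Let $\phi$ be this field read in the chart, plus $Q\varphi$. Then $\mu=\mu_\phi$ and $A=A_\phi$ in the chart. Moreover, $\phi$ is a Dirichlet GFF on $\D_4$ plus a harmonic function determined by the field outside, whose supremum on $\D_3$ has Gaussian tails. Until the last step of Subsection \ref{sec:cont}, $\E$ refers to such a field. All constants are uniform in $x$ and in the positions of the insertions.

For $k\ge0$, let $\rho_k=2^{-k}$ and let $c_k$ be the average of $\phi$ on $\partial\D_{\rho_k}$. Put
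\[
\xi_k=\rho_k^{\gamma Q}e^{\gamma c_k},\qquad \phi_k=\phi(\rho_k\,\cdot)-c_k,\qquad m_k=\mu(\D_{\rho_k}),\qquad \mu_k=\mu|_{\Sigma\setminus\D_{\rho_k}} .
\]
Then $m_k=\xi_k\mu_{\phi_k}(\D)$ and $A_\phi(\rho_k\ell)=\xi_kA_{\phi_k}(\ell)$. Let $\mathcal F_k$ be generated by the field outside $\D_{\rho_k}$. Given $\mathcal F_k$, the field $\phi_k$ on $\D$ has the law of $h^\D+\psi_k$, where $\psi_k$ is harmonic, $\mathcal F_k$-measurable and zero at $0$. Finally, put
\[
R=\mu_0(\Sigma),\qquad M_\alpha=R^{\beta-\alpha}+\mu(\Sigma)^{\beta-\alpha}.
\]

The derivative of $F_z$ with respect to the mass at $y$ is
\[
DF_z(\nu;y)=f(y)\nu(\Sigma)^{\beta-1-z}+(\beta-1-z)\nu(f)\nu(\Sigma)^{\beta-2-z}.
\]
We write $G_z(\nu)=DF_z(\nu;x)$. For measures $\mu_k\le\nu\le\nu'\le\mu$ and $0\le j\le1$, we have
\begin{align}
|F_z(\nu')-F_z(\nu)|&\le C_z\,m_k^{j}M_{a+j},\label{eq:F1}\\
|F_z(\nu')-F_z(\nu)-G_z(\mu)(\nu'-\nu)(\Sigma)|&\le C_z\,m_kM_{a+1}\big(1\wedge(\rho_k+m_k/R)\big).\label{eq:F2}
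\end{align}
Both follow from the mean value theorem. For \eqref{eq:F1}, when $m_k>\nu(\Sigma)$, use instead $|F_z(\nu)|\le\nu(\Sigma)^{\beta-a}$. Similarly, the pairs $(G,\alpha)=(F_1,1)$ and $(G,\alpha)=(G_z,a+1)$ satisfy
\begin{equation}\label{eq:F3}
|G(\mu)|+|G(\mu_l)|\le C_zM_\alpha,\qquad |G(\mu)-G(\mu_l)|\le C_zM_\alpha(1\wedge m_l/R).
\end{equation}

For $|\alpha-1|\le\eps$, let $\PP_{k,\alpha}$ be the law weighted by $\xi_k^\alpha$ and normalized. Choose $p\in(1,4/\gamma^2)$ such that
\begin{equation}\label{eq:p}
\frac1p+\frac{(\beta-1)_+}{4/\gamma^2-1}<1 .
\end{equation}
This is possible because $\beta\le4/\gamma^2-1$, so the second term is less than $1-\gamma^2/4$. For a functional $\Psi$ of the field on $\D$, put
\[
\|\Psi\|_*=\|\Psi(L)\|_{L^p}+\sup_{k,\alpha}\|\Psi(\phi_k)\|_{L^p(\PP_{k,\alpha})}.
\]

\begin{lemma}\label{lem:tilt}
There exist $p_1>1$ and $\eta>0$ such that the following hold for all small $\eps$ and $|\alpha-1|\le\eps$.
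\begin{enumerate}
\item[(1)] $\E[\xi_k^\alpha]\le C\rho_k^{\zeta(\alpha)}$, and $\|\Psi(\phi_k)M_\alpha\|_{L^{p_1}(\PP_{k,\alpha})}\le C\|\Psi\|_*$.
\item[(2)] $\E_{k,\alpha}[1\wedge m_l/R]\le C\rho_l^{\eta}$ for $l\le k$.
\item[(3)] Let $j\ge0$, $z\in\mathcal S$ and $j+a_+\le1+\eps$. The functionals
\[
e^{C\|\psi_{k+1}\|}(\xi_{k+1}/\xi_k)^a(m_k/\xi_k)^j\quad\text{and}\quad \n[A_{\phi_k}(s\omega)^a](m_k/\xi_k)^j,\qquad \tfrac14\le s\le\tfrac12,
\]
have uniformly bounded $\|\cdot\|_*$ norms.
\end{enumerate}
\end{lemma}

\begin{proof}
The mean of $c_k$ is bounded and its variance is $\log(1/\rho_k)+O(1)$. This gives the first bound. Under $\PP_{k,\alpha}$, the field is shifted by $\alpha\gamma\Cov(\cdot,c_k)$. This shift is bounded outside $\D_3$. On $\D_3$ it equals $-\alpha\gamma\log(|y|\vee\rho_k)$ plus a bounded harmonic function.

In particular, $\mu$ is dominated by a measure with an additional $\alpha\gamma$-insertion at $x$. By Lemma \ref{lem:ins}, $\mu(\Sigma)$ has bounded moments of all orders below $(4/\gamma^2-1)\wedge(4/\gamma^2+1-2\alpha)$, and $R$ has bounded moments of all negative orders. H\"older's inequality and \eqref{eq:p} now give (1).

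The logarithmic shift is constant on $\D_{\rho_k}$. Hence $\phi_k$ can be coupled with $L$ so that the supremum of their difference on $\D$ has uniformly Gaussian tails. The norm $\|\psi_{k+1}\|$ and the increment $c_{k+1}-c_k$ also have uniformly Gaussian tails. Since $(1+\eps)p<4/\gamma^2$, statement (3) follows from H\"older's inequality and Lemmas \ref{lem:mom} and \ref{lem:ins}.

Finally, for $0<u<1$, a decomposition into dyadic annuli gives
\[
\E_{k,\alpha}[m_l^u]\le C\sum_{i\ge l}\rho_i^{\zeta(u)-\alpha\gamma^2u}.
\]
The exponent is positive for small $u$, because $\gamma<Q$. We obtain (2) from $1\wedge m_l/R\le(m_l/R)^{u/2}$ and the Cauchy--Schwarz inequality.
\end{proof}

The next lemma says that the field in a small disc is almost independent of the weight. From now on, $\eta>0$ may decrease from line to line. In Lemma \ref{lem:fusion} it does not depend on $\eps$, and we take $\eps$ so small that its error term is $O(\rho_k^{2+\eta/2})$.

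\begin{lemma}\label{lem:fusion}
Let $\alpha=\re w$ satisfy $|\alpha-1|\le\eps$, and suppose that $(G,\alpha)$ satisfies \eqref{eq:F3}. Then
\[
\E[\xi_k^w\,\Psi(\phi_k)\,G(\mu)]=\E[\Psi(L)]\,\E[\xi_k^wG(\mu)]+O\big(C_z\|\Psi\|_*\,\rho_k^{\zeta(\alpha)+\eta}\big).
\]
\end{lemma}

\begin{proof}
We may assume $\E[\Psi(L)]=0$ and $k\ge4$. Let $l=\lfloor k/2\rfloor$. By \eqref{eq:F3}, Lemma \ref{lem:tilt} and H\"older's inequality, we may replace $G(\mu)$ by the $\mathcal F_l$-measurable variable $G(\mu_l)$.

Given $\mathcal F_l$, we compare $\phi_l=h^\D+\psi_l$ with $L=h^\D+\psi^*$. Multiply $\psi_l-\psi^*$ by a radial cutoff that equals $1$ on $\D_{2^{l-k}}$ and vanishes outside the disc of twice that radius. The product has zero circle averages, and its Dirichlet norm is at most $C2^{l-k}(\|\psi_l\|+\|\psi^*\|)$. The circle averages of $h^\D$ about $0$ are independent of the remaining part of the field. By the Cameron--Martin theorem and the scale invariance of $L$, the law of $\phi_k$ given $(\mathcal F_l,c_k)$ is therefore within total variation distance $C2^{l-k}(1+\|\psi_l\|)$ of the law of $L$.

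This conditional law is the same under $\PP_{k,\alpha}$. So under $\PP_{k,\alpha}$ we can construct a copy of $L$, independent of $(\mathcal F_l,c_k)$, that differs from $\phi_k$ with probability at most $C2^{l-k}$. With $\Psi(L)$ in place of $\Psi(\phi_k)$, the expectation vanishes. The difference is bounded by H\"older's inequality, as in Lemma \ref{lem:tilt} (1).
\end{proof}

\subsection{Meromorphic continuation}\label{sec:cont}

\begin{proposition}\label{prop:cont}
The integral \eqref{eq:M} converges absolutely for $1<a\le1+\eps$. It extends meromorphically to $\mathcal S$ and is bounded by $C_z$. Its only possible poles are simple, at $1$ and $0$, with residues $c_\gamma\E[W]$ and $a_{\gamma,\chi}\E[W]$.
\end{proposition}

\begin{proof}
We first study \eqref{eq:local}. Put
\[
O_k=\int_0^{\rho_k/2}\E[Y_r\mid\mathcal F_k]\frac{dr}{r^3},\qquad I_k=\int_{\rho_k/4}^{\rho_k/2}Y_r\frac{dr}{r^3},\qquad J_z(\phi_k)=\int_{1/4}^{1/2}\n[A_{\phi_k}(s\omega)^z]\frac{ds}{s^3}.
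\]
By scaling and \eqref{eq:Y},
\begin{equation}\label{eq:OI}
O_k=\xi_k^z\big(4^kP_z(\psi_k)+\tilde P_{k,z}(\psi_k)\big),\qquad I_k=\xi_k^z\big(4^kJ_z(\phi_k)+O(J_a(\phi_k))\big).
\end{equation}
Here $\tilde P_{k,z}$ comes from the curvature terms in \eqref{eq:Y}. By \eqref{eq:exp2}, it is the sum of $K2^{-\zeta(z)}B_3(z)/(2\zeta(z))$ and a function holomorphic on $\mathcal S$. It is bounded by $C_ze^{C\|\psi_k\|}$ uniformly in $k$, and its residue at $0$ is $K/(6\pi\gamma Q)$.

For $\rho_n/4<r\le\rho_n/2$, we write
\[
F_z(\mu)=F_z(\mu_0)+\sum_{k<n}\big(F_z(\mu_{k+1})-F_z(\mu_k)\big)+\big(F_z(\mu)-F_z(\mu_n)\big).
\]
Since $\mu_{k}$ is $\mathcal F_{k}$-measurable, \eqref{eq:local} equals $\E[O_0F_z(\mu_0)]+\sum_{k\ge0}T_k(z)$, where
\[
T_k(z)=\E\big[O_{k+1}\big(F_z(\mu_{k+1})-F_z(\mu_k)\big)\big]+\E\big[I_k\big(F_z(\mu)-F_z(\mu_k)\big)\big].
\]
For $a>1$, the bounds in Step 1 also hold with $Y_r$ replaced by the corresponding integral of absolute values. This justifies the rearrangement and proves the absolute convergence.

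We have $|F_z(\mu_0)|\le\mu(f)M_{a+1}$. By Girsanov's theorem and Lemma \ref{lem:ins}, the right side has a finite moment of some order greater than $1$. So $\E[O_0F_z(\mu_0)]$ is meromorphic on $\mathcal S$ and bounded by $C_z$. The estimates below show likewise that each $T_k$ is meromorphic on $\mathcal S$.

\smallskip
\emph{Step 1: the range $\eps\le a\le1+\eps$.} Use \eqref{eq:F1} with $j=1+\eps-a$, and Lemma \ref{lem:tilt} with $\alpha=1+\eps$. We get
\[
|T_k(z)|\le C_z\rho_k^{\zeta(1+\eps)-2},
\]
which is summable. The only pole in this range is $z=1$, where $O_k$ has residue $c_\gamma4^k\xi_k$. The sequence $4^k\xi_k$ is a martingale because $\zeta(1)=2$. So the residues telescope, and their sum is $c_\gamma\lim_k4^k\E[\xi_kF_1(\mu_k)]$. By \eqref{eq:F3} and Lemma \ref{lem:tilt}, we may replace $\mu_k$ by $\mu$. Apply Lemma \ref{lem:fusion} to the total mass of $\D$, for which $\E[\mu_L(\D)]=\pi$. The residue of \eqref{eq:local} at $1$ is then
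\begin{equation}\label{eq:res1}
c_\gamma\lim_{k\to\infty}\frac{\E[m_kF_1(\mu)]}{\pi\rho_k^2}.
\end{equation}

\emph{Step 2: the range $|a|\le\eps$.} Consider first the terms of \eqref{eq:OI} without the factor $4^k$. By \eqref{eq:F1} with $j=1$, their contribution to $T_k$ is $O(C_z\rho_k^{\zeta(1+a)})$, which is summable. Together with $\E[O_0F_z(\mu_0)]$, they have a simple pole at $0$. Its residue telescopes to
\begin{equation}\label{eq:res0a}
\frac K{6\pi\gamma Q}\,\E[F_0(\mu)].
\end{equation}

The remaining part of $T_k$ is holomorphic in this range. By \eqref{eq:F2} and Lemma \ref{lem:tilt}, it equals
\[
4^k\E[\xi_k^{z+1}\Psi_z(\phi_k)G_z(\mu)]+O(C_z\rho_k^\eta),
\]
where
\[
\Psi_z(\phi_k)=4\Big(\frac{\xi_{k+1}}{\xi_k}\Big)^zP_z(\psi_{k+1})\frac{m_k-m_{k+1}}{\xi_k}+J_z(\phi_k)\frac{m_k}{\xi_k}.
\]
The functional $\Psi_z$ does not depend on $k$, and $\|\Psi_z\|_*\le C_z$. Put
\[
S(z)=\E[\Psi_z(L)],\qquad v_k(z)=4^k\E[\xi_k^{z+1}G_z(\mu)].
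\]
By Lemma \ref{lem:fusion}, the remaining part of $T_k$ is $S(z)v_k(z)+O(C_z\rho_k^\eta)$. The errors are holomorphic and summable.

Apply Lemma \ref{lem:fusion} once more, to the functional $(\xi_{k+1}/\xi_k)^{z+1}$. Its expectation for $L$ is $2^{-\zeta(z+1)}$. We obtain
\[
v_{k+1}(z)=2^{2-\zeta(z+1)}v_k(z)+e_k(z),\qquad |e_k(z)|\le C_z\rho_k^\eta .
\]
For $0<a\le\eps$ the series $\sum_kv_k$ converges absolutely by Lemma \ref{lem:tilt}, and
\begin{equation}\label{eq:geom}
\sum_{k\ge0}v_k(z)=\frac{v_0(z)+\sum_ke_k(z)}{1-2^{2-\zeta(z+1)}}.
\end{equation}
The right side is meromorphic for $|a|\le\eps$. Indeed,
\[
2-\zeta(z+1)=-\gamma(Q-\gamma)z+\gamma^2z^2/2
\]
has real part at most $C\eps-\gamma^2(\operatorname{Im}z)^2/2$. For small $\eps$, the denominator therefore vanishes only at $z=0$, and it is bounded away from zero outside a neighbourhood of $0$. This proves the continuation and the bound $C_z$.

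At $z=0$ the numerator of \eqref{eq:geom} is $\lim_kv_k(0)$. As in Step 1, we may replace $\xi_k$ by $m_k/\pi$ in this limit. Since $f$ is smooth, we may also replace $DF_0(\mu;x)$ by $DF_0(\mu;y)$ for $y\in\D_{\rho_k}$. The residue of $S(z)\sum_kv_k(z)$ at $0$ is thus
\begin{equation}\label{eq:res0b}
\frac{S(0)}{\gamma(Q-\gamma)\log2}\,\lim_{k\to\infty}\frac1{\pi\rho_k^2}\E\Big[\int_{\D_{\rho_k}}DF_0(\mu;y)\,\mu(dy)\Big].
\end{equation}

\emph{Step 3: the value of $S(0)$.} We have $J_0=6\n(1)$, $\E[\mu_L(\D)]=\pi$ and $\E[\mu_L(\D\setminus\D_{1/2})]=3\pi/4$. So the term $-2\n(1)$ in Corollary \ref{cor:P} cancels the contribution of $J_0$. Let $\psi_1^*$ be the harmonic part of $L$ in $\D_{1/2}$, rescaled to $\D$. Then
\[
S(0)=\frac4{12\pi Q^2}\,\E\big[(|\nabla\psi^*_1(0)|^2-2)\,\mu_L(\D\setminus\D_{1/2})\big].
\]
The vector $\nabla\psi_1^*(0)$ is standard Gaussian. A $\gamma$-insertion at $y\in\D\setminus\D_{1/2}$ shifts it by a vector of length $\gamma/(2|y|)$. By Girsanov's theorem,
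\[
S(0)=\frac{\gamma^2}{12\pi Q^2}\int_{\D\setminus\D_{1/2}}\frac{dy}{|y|^2}=\frac{\gamma^2\log2}{6Q^2}.
\]

\emph{Step 4: integration over $x$.} All the estimates are uniform, so $\mathcal M$ has the stated continuation. The expressions in \eqref{eq:res1}, \eqref{eq:res0a} and \eqref{eq:res0b} have the same homogeneity as \eqref{eq:local}. We can therefore undo the two Girsanov transformations. This replaces $F_0$, $F_1$ and $DF_0$ by $W$, $W/\mu(\Sigma)$ and the derivative $DW$ respectively.

The disc $\D_{\rho_k}$ is a geodesic ball about $x$. Its area does not depend on $x$ and is asymptotic to $\pi\rho_k^2$. By Fubini's theorem, the integral of \eqref{eq:res1} over $x$ is $c_\gamma\E[W]$. Likewise, the limit in \eqref{eq:res0b} integrates to
\[
\E\Big[\int_\Sigma DW(y)\,\mu(dy)\Big]=\frac{\chi Q}\gamma\,\E[W],
\]
by Euler's identity for homogeneous functions. Since $Kv(\Sigma)=2\pi\chi$, the residue at $0$ is $\E[W]$ times
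\begin{equation}\label{eq:sum}
\frac{\chi}{3\gamma Q}+\frac{\gamma}{6Q^2(Q-\gamma)}\cdot\frac{\chi Q}\gamma=\frac{2\chi}{3\gamma^2Q(Q-\gamma)}=a_{\gamma,\chi}.
\end{equation}
In the last equality we used $\gamma^2Q(Q-\gamma)=4-\gamma^4/4$.
\end{proof}

\begin{remark}
The first term in \eqref{eq:sum} comes from the curvature. The second comes from the area constraint: the mass near a small loop affects the weight $W$, and this effect resonates at $z=0$. For $\chi\ne0$, each term tends to $\chi/6$ and to $0$ respectively as $\gamma\to0$.
\end{remark}

\subsection{Proofs of the theorems}\label{sec:end}

\begin{lemma}\label{lem:large}
We have $\int_{\rm large}\E[W\hat A^{-\eps}]\,d\Lambda<\infty$.
\end{lemma}

\begin{proof}
By Girsanov's theorem and Lemma \ref{lem:ins}, $W\mu(\Sigma)^\eps\in L^q$ for some $q>1$. For $\chi=2$ this uses $\mu(f_j)^q\le\mu(f_j)\mu(\Sigma)^{q-1}$ and $2Q/\gamma-3<4/\gamma^2-1$. Let $q'$ be the conjugate exponent. By H\"older's inequality, the integral is at most
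\[
C\int_\Sigma v(dx)\int_0^\infty\frac{dT}T\,p_T(x,x)\,\PP^T_x(\text{large})^{1/q}\big(\E^T_x\E[A^{-\eps q'}]\big)^{1/q'}.
\]
We have $p_T(x,x)\le C(1\vee T^{-1})$ and $\PP_x^T(\text{large})\le Ce^{-c/T}$. By Lemma \ref{lem:mom} (2), the last factor is $O(T^{-\eps})$ for $T\ge2$ and $O(T^{-C})$ for $T\le2$. So the integral converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heat}]
Let $k(t)=2e^{-t}-e^{-2t}=1-(1-e^{-t})^2$. By Lemma \ref{lem:trace},
\[
\mathcal N(z):=\int_0^\infty t^{z-1}k(t)\,\mathbf E[\HH(t)]\,dt=\frac1{\E[W]}\int\E[W\hat A^zk(\hat A)]\,d\Lambda,\qquad 1<a\le1+\eps .
\]
For $z\in\mathcal S$ we have $t^a(1-k(t))\le t^{1+\eps}$ and $t^ak(t)\le Ct^{-\eps}$. We use the first bound for small loops and the second for large loops. By Proposition \ref{prop:cont} and Lemma \ref{lem:large}, the function $\mathcal N-\mathcal M/\E[W]$ is bounded and holomorphic on $\mathcal S$. So $\mathcal N$ has polynomial growth, with residues $c_\gamma$ at $1$ and $a_{\gamma,\chi}$ at $0$.

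On the line $a=1+\eps$,
\[
\mathcal N(z)=\Gamma(z)\,\mathbf E\sum_n\big(2(\lambda_n+1)^{-z}-(\lambda_n+2)^{-z}\big).
\]
The sum converges absolutely in $L^1$ because $k(t)\ge e^{-t}$. Stirling's formula gives $|\mathcal N(z)|\le Ce^{-|\operatorname{Im}z|}$ on this line.

For a large integer $N$, the function $z(z-1)(z+2)^{-N}\mathcal N(z)$ is bounded and holomorphic on $\mathcal S$. The logarithm of its modulus is subharmonic, and is therefore bounded by the Poisson integral of its boundary values. It follows that $\mathcal N$ decays exponentially in $|\operatorname{Im}z|$, uniformly for $-\eps/2\le a\le1+\eps$. We apply Mellin inversion and move the contour to $a=-\eps/2$. This gives
\[
k(t)\,\mathbf E[\HH(t)]=\frac{c_\gamma}t+a_{\gamma,\chi}+O(t^{\eps/2}).
\]
Since $k(t)=1+O(t^2)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polyakov}]
A dilation of $D$ multiplies $\mu$ by a constant, which amounts to rescaling $\delta$. We may therefore assume that the support of $\psi$ is at distance more than $2$ from $\partial D$. By Lemma \ref{lem:trace}, the first part of $\mathcal L_\delta(\mu)$ is $\int\theta(A_h/\delta)d\Lambda$, the integral being over loops in $D$. Its expectation is finite. Indeed, $\theta(t)\le Ct^{1+\eps}$, and Kahane's inequality and \eqref{eq:scale} bound the expectation by a multiple of $\int_0^{\operatorname{diam}D}r^{\zeta(1+\eps)-3}dr$.

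Consider $\int\E[\theta(A_{h+\psi}/\delta)-\theta(A_h/\delta)]\,d\Lambda$. The loops $x+r\omega$ with $r>1/2$ have finite total measure, so their contribution tends to $0$ by dominated convergence. The other loops contribute only if $x$ lies in the $1/2$-neighbourhood $U$ of the support of $\psi$.

For $x\in U$, write $h(x+\cdot)=h^\D+c^x+\psi^x$ on $\D$, with $c^x$ constant and $\psi^x$ harmonic and zero at $0$. The Mellin transform of the remaining contribution is
\[
\mathcal N(z)=\int_U\E\Big[e^{\gamma z(c^x+\psi(x))}P_z\big(\psi^x+\psi(x+\cdot)-\psi(x)\big)-e^{\gamma zc^x}P_z(\psi^x)\Big]dx .
\]
By Corollary \ref{cor:P}, it is meromorphic on $\mathcal S$ with polynomial growth. Since $\E[\mu(dx)]=\E[e^{\gamma c^x}]dx$, its residue at $1$ is $c_\gamma\E\int(e^{\gamma\psi}-1)d\mu$. Since $\psi^x$ is centred and $\int\Delta\psi=0$,
\[
\mathcal N(0)=\frac1{12\pi Q^2}\int|\nabla\psi|^2dx.
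\]

The function $\hat\theta(z)=\int_0^\infty\theta(t)t^{-z-1}dt=z^{-1}\int_0^\infty\theta'(t)t^{-z}dt$ decays faster than any power on vertical lines. Its only pole is at $0$, with residue $1$. The contribution under study is therefore
\[
\frac1{2\pi i}\int_{\re z=1+\eps}\delta^{-z}\hat\theta(z)\mathcal N(z)dz=\frac{c_\gamma\hat\theta(1)}\delta\,\E\int(e^{\gamma\psi}-1)d\mu+\mathcal N(0)+O(\delta^{\eps}).
\]
The first term on the right is exactly the one removed in the definition of $\mathcal L_\delta$.
\end{proof}

\section{Proof of the formula for the mean square radius}\label{sec:ward}

In this section we prove Proposition \ref{prop:ward}. We compare the Liouville clock with the ordinary clock by a mass transport argument, and then apply an inversion. The field is the whole plane GFF. Its additive constant does not affect the averages $\av\cdot$, and modulo constants its law is M\"obius invariant.

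Write $\Cov_A$ and $\Cov_\circ$ for covariances under $\av\cdot$ and $\av\cdot_\circ$, and put
\[
V=\E\big[\av{|b|^2}-|\av b|^2\big],\qquad V_\circ=\E\big[\av{|b|^2}_\circ-|\av b_\circ|^2\big]=\frac13-\frac16=\frac16 .
\]
We have to prove that $\gamma QV=2V_\circ$. The value of $B_1'(0)$ then follows, because the law of the normalized clock is unchanged by dilations, and so $B_1'(0)=\gamma^2V/(4\pi)$.

\begin{proof}[Proof of Proposition \ref{prop:ward}]
Let $f\in C_c^\infty(\mathbb R^2)$ be radial and equal to $1$ near $0$. Let $k\in C_c^\infty(0,\infty)$ be nonnegative and nonzero, and let $T$ be the duration of a loop. For a fixed shape of the loop, both $\E\av f$ and $\av f_\circ$ have integral $\int f\,dx$ over all translations. Hence
\begin{equation}\label{eq:mt}
\int k(T/\delta)\big(\E\av f-\av f_\circ\big)\,d\Lambda=0 .
\end{equation}

Let $\iota(y)=1/y$ in complex notation. Put $u=f\circ\iota$ and $\psi=\log|\iota'|=-2\log|y|$. The function $u$ is $0$ near $0$ and $1$ near $\infty$, so
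\begin{equation}\label{eq:flux}
\int\nabla u\cdot\nabla\psi\,dx=-4\pi,\qquad\int\Delta u\,dx=0 .
\end{equation}
The map $\iota$ preserves $\Lambda$. It multiplies the ordinary clock by $e^{2\psi}$ and, in law, the Liouville clock by $e^{\gamma Q\psi}$ up to a constant factor. So \eqref{eq:mt} becomes
\begin{equation}\label{eq:mt2}
\int k\big(T\av{e^{2\psi}}_\circ/\delta\big)\Big\{\E\frac{\av{ue^{\gamma Q\psi}}}{\av{e^{\gamma Q\psi}}}-\frac{\av{ue^{2\psi}}_\circ}{\av{e^{2\psi}}_\circ}\Big\}d\Lambda=0 .
\end{equation}

We let $\delta\to0$. In \eqref{eq:mt} only loops meeting the support of $\nabla f$ contribute. Those of diameter greater than $\delta^{1/3}$ have total mass $o(1)$, by the Gaussian tail of $|b|_\infty$. The remaining loops in \eqref{eq:mt2} can be written $x+\sqrt Tb$, where $x$ lies in a fixed compact annulus, $T$ is comparable to $\delta$, and $\sqrt T|b|_\infty=O(\delta^{1/3})$.

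With all derivatives evaluated at $x$, Taylor's formula shows that the braces in \eqref{eq:mt2} equal
\begin{multline*}
\sqrt T\,\nabla u\cdot\big(\E\av b-\av b_\circ\big)+T\Big\{\gamma Q\,\E\Cov_A(\nabla u\cdot b,\nabla\psi\cdot b)-2\Cov_\circ(\nabla u\cdot b,\nabla\psi\cdot b)\Big\}\\
+\frac T2\Big\{\E\av{\nabla^2u(b,b)}-\av{\nabla^2u(b,b)}_\circ\Big\}+O(T^{3/2}|b|_\infty^3).
\end{multline*}
With $\tau=Te^{2\psi(x)}/\delta$, the first factor equals
\[
k(\tau)+2\sqrt T\,\tau k'(\tau)\,\nabla\psi\cdot\av b_\circ+O(T|b|_\infty^2).
\]
We integrate the product against $dx\,dT\,\PP(db)/(2\pi T^2)$. The terms of order $T^{3/2}$ and higher contribute $O(\sqrt\delta)$. In the other terms, the restriction on $|b|_\infty$ can be removed at a cost $o(1)$.

The term of order $\sqrt T$ vanishes by the symmetry $b\mapsto-b$. The term of order $T$ that contains $k'$ vanishes because $\int_0^\infty\tau k'(\tau)\,d\tau/\tau=0$. By rotation invariance, what remains is
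\[
\frac1{2\pi}\int_0^\infty k(\tau)\frac{d\tau}\tau\int\Big\{\frac{\gamma QV-2V_\circ}2\,\nabla u\cdot\nabla\psi+C\,\Delta u\Big\}dx=0 .
\]
By \eqref{eq:flux}, we conclude that $\gamma QV=2V_\circ=1/3$.
\end{proof}

\section{Examples}\label{sec:ex}

We first evaluate the expansion in some cases. We then compare the two theorems with the prediction recalled in the introduction. Let $Q_c=(Q^2-c/6)^{1/2}$ for small $c$, and let $\gamma_c\in(0,2)$ be the corresponding parameter.

\subsection{Spheres and tori}

The unit area quantum sphere with $\gamma=\sqrt{8/3}$ is the Brownian sphere with its conformal structure. For it, Theorem \ref{thm:heat} reads
\[
\mathbf E[\HH(t)]=\frac3{2\pi t}+\frac35+O(t^\eps).
\]
For the spheres with $\gamma=\sqrt2$ and $\gamma=\sqrt3$, the constant terms are $4/9$ and $16/21$. On any torus the constant term is $0$. In general it does not depend on the conformal structure. Since $c_\gamma$ determines $\gamma$, the expected heat trace determines both $\gamma$ and the genus.

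\subsection{The string susceptibility}

A surface of area $\mathsf a$ has heat trace $\HH(t/\mathsf a)$. With a cutoff at time $\delta$, minus the logarithm of the product $\det'$ of its nonzero eigenvalues is $\int_\delta^\infty(\HH(t/\mathsf a)-1)dt/t$. The part of this integral over $t\ge\mathsf a$ depends on neither $\mathsf a$ nor $\delta$. By Theorem \ref{thm:heat}, the other part has expectation
\[
\frac{c_\gamma\mathsf a}\delta+(a_{\gamma,\chi}-1)\log\frac{\mathsf a}\delta+C+o(1).
\]
The first term shifts the cosmological constant. Apart from it, the logarithm of the weight $(\det'/\mathsf a)^{-c/2}$ depends on the area, on average, through $\frac c2a_{\gamma,\chi}\log\mathsf a$.

The law of the area in Liouville theory is proportional to $\mathsf a^{-1-\chi Q/\gamma}d\mathsf a$. The prediction of \cite{KPZ,Da,DK} thus requires
\[
\frac d{dc}\Big|_{c=0}\Big(-\frac{\chi Q_c}{\gamma_c}\Big)=\frac{a_{\gamma,\chi}}2 .
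\]
This identity holds. At $c=0$ we have $Q_c'=-1/(12Q)$ and $\gamma_c'=-Q_c'\gamma/(Q-\gamma)$, so the left side equals $\chi/(3\gamma^2Q(Q-\gamma))$, which is half of \eqref{eq:sum}.

\subsection{The variance of the field}

In the setting of Theorem \ref{thm:polyakov}, put
\[
(h,\psi)_\nabla=\frac1{2\pi}\int\nabla h\cdot\nabla\psi,\qquad \mathcal E_\psi(h)=\exp\Big((h,\psi)_\nabla-\tfrac12(\psi,\psi)_\nabla\Big).
\]
The predicted effect of the weight $e^{c\mathcal L_\delta/2}$ is to replace the conformal factor $h/Q$ by $h/Q_c$. The formal derivative at $c=0$ of the weighted expectation of $\mathcal E_\psi$ is $\frac12\Cov(\mathcal E_\psi,\mathcal L_\delta(\mu))$. By the Cameron--Martin theorem and Theorem \ref{thm:polyakov},
\[
\lim_{\delta\to0}\frac12\Cov\big(\mathcal E_\psi,\mathcal L_\delta(\mu)\big)=\frac{(\psi,\psi)_\nabla}{12Q^2}=\frac d{dc}\Big|_{c=0}\E\Big[\mathcal E_\psi\Big(\frac Q{Q_c}h\Big)\Big].
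\]
So the prediction holds to first order on the linear span of the $\mathcal E_\psi$, which is dense in $L^2$.

\appendix
\section{PCAFs of Brownian loops}\label{app}

Let $p_T$ be the heat kernel of $\frac12\Delta_g$, and let $\PP_x^T$ be the law of the bridge of duration $T$ from $x$ to $x$. The loop measure is
\begin{equation}\label{eq:root}
\Lambda=\int_\Sigma v(dx)\,\frac{\mathbf m_x(d\ell)}{T(\ell)},\qquad\mathbf m_x=\int_0^\infty p_T(x,x)\,\PP^T_x\,dT .
\end{equation}
The measure $\mathbf m_x$ is conformally invariant up to time change, and so is $\Lambda$ on functionals that ignore the root \cite{LW}. In a chart with $g=e^{2\varphi}|dy|^2$, the duration for $g$ is the Euclidean duration times $\av{e^{2\varphi}}_\circ$. This gives \eqref{eq:M}. In a planar domain we keep only the loops that stay in it.

For Brownian motion, the PCAF of $\mu$ is the limit of $\int_0^tr^{\gamma^2/2}e^{\gamma h_r(\ell_s)}ds$ as $r\to0$ \cite{GRV,AK}. For a fixed path it is the GMC of $h$ with respect to the occupation measure \cite{O}. Each half of a bridge is absolutely continuous with respect to Brownian motion, after time reversal for the second half, and the density is bounded uniformly in $T$. This defines the total length $A$ of a loop.

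We use three consequences. Adding a continuous function $\psi$ to the field multiplies the clock by $e^{\gamma\psi}$. Under a conformal map $\iota$, the clock is preserved if $h$ is replaced by $h\circ\iota+Q\log|\iota'|$ \cite{B}. Finally, Kahane's inequality \cite{K,S} applies: if two covariances differ by at most $C_0$, then the $u$-th moments of the normalized chaoses agree up to a factor $e^{C(u)C_0}$.

\begin{lemma}\label{lem:trace}
Almost surely, for every Borel function $f\ge0$ on $(0,\infty)$,
\[
\int f(A)\,d\Lambda=\int_0^\infty f(t)\HH_\mu(t)\frac{dt}t .
\]
\end{lemma}

\begin{proof}
This is a form of the bridge decomposition used in \cite{RV,BW}, and we recall the argument. For $\sigma>0$, let $q_T(x,y)$ be the kernel of the Feynman--Kac semigroup with weight $e^{-\sigma A}$. Then $G_\sigma=\int_0^\infty q_T\,dT$ is the kernel on $L^2(\mu)$ of the $\sigma$-resolvent of the time-changed process. By Kac's moment formula and the semigroup property,
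\begin{align*}
\int p_T(x,x)\E_x^T[A^2e^{-\sigma A}]\,v(dx)&=2\iint\int_0^T(T-s)\,q_s(y,y')q_{T-s}(y',y)\,ds\,\mu(dy)\mu(dy')\\
&=T\iint\int_0^Tq_s(y,y')q_{T-s}(y',y)\,ds\,\mu(dy)\mu(dy').
\end{align*}
Integrating against $dT/T$, we get
\[
\int A^2e^{-\sigma A}d\Lambda=\iint G_\sigma^2\,d\mu\,d\mu=\sum_n(\lambda_n+\sigma)^{-2}=\int_0^\infty te^{-\sigma t}\HH_\mu(t)\,dt .
\]
These quantities are finite, since the resolvent is a Hilbert--Schmidt operator; see \cite{AK,BW}. The claim follows from the uniqueness of Laplace transforms.
\end{proof}

\begin{lemma}\label{lem:mom}
\begin{enumerate}
\item[(1)] For every real $u<4/\gamma^2$, we have $\n\E[A_L(\omega)^u]<\infty$.
\item[(2)] On $\Sigma$, for every $u>0$ and uniformly in $x$, the expectation $\E_x^T\E[A^{-u}]$ is $O(T^{-u})$ for $T\ge2$ and $O(T^{-C})$ for $T\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For planar Brownian motion and the massive GFF, \cite[Theorem 2.10 and Proposition 2.12]{GRV} state the following. The clock $A_1$ has finite moments of every order in $(0,4/\gamma^2)$. If $\tau_r$ is the exit time of the ball of radius $r\le1$, then $\E[A_{\tau_r}^{-u}]\le Cr^{-C}$ for every $u>0$.

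For $T\le1$, decompose according to the first $j$ such that $\tau_{2^{-j}\sqrt T}\le T$. This event has probability at most $Ce^{-c4^j}$, so the Cauchy--Schwarz inequality gives $\E[A_T^{-u}]\le CT^{-C}$. By Kahane's inequality in a chart, the same bound holds on $\Sigma$. For $T\ge1$, split the path into unit time intervals and use the convexity of $t^{-u}$. This gives $\E[A_T^{-u}]\le CT^{-u}$. Absolute continuity on the first half of the bridge yields (2).

Using both halves, we see that the length of $b$ for the massive GFF has all moments of order $u<4/\gamma^2$. The covariance of this field along $b$ and that of $L$ along $b/|b|_\infty$ differ by at most $C+C\big|\log|b|_\infty\big|$. The variable $|b|_\infty$ has moments of all real orders. Kahane's and H\"older's inequalities give (1).
\end{proof}

We finally recall the moments of the Liouville measure, see \cite{K} and \cite[Lemma 3.10]{DKRV}. An $\alpha$-insertion at $y$ is a shift of the field by $-\alpha\log d(y,\cdot)$ plus a bounded function. The statement is local, so by Kahane's inequality it holds on every surface.

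\begin{lemma}\label{lem:ins}
Consider finitely many insertions $0\le\alpha_i<Q$, at mutual distances bounded below. The mass of a nonempty open set has bounded moments of every real order
\[
u<\frac4{\gamma^2}\wedge\min_i\frac{2(Q-\alpha_i)}\gamma .
\]
\end{lemma}

\end{document}
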